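\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\oo}{\mathfrak o}
\newcommand{\OO}{\mathfrak O}
\newcommand{\cL}{\mathcal L}
\newcommand{\bh}{\mathbf h}
\newcommand{\bI}{\mathbf I}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
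\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}

\title{Reciprocity at Primes of Bad Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Voll proved functional equations for the local zeta functions of rings at primes of good reduction, and the reciprocity of Igusa functions and Hall--Littlewood--Schubert series is their combinatorial counterpart. At bad primes these equations can fail. We show that they hold for every ring of rank $n$ and every prime $p>p_0(n)$, however bad the reduction, provided that the ramification index changes sign when $p$ is inverted. This gives functional equations for orders in number fields at ramified primes. We also prove functional equations at ramified primes for the ideal zeta functions of all class-two, and all free, nilpotent Lie rings over number rings. This answers a question of Carnevale, Schein and Voll.
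\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zeta functions counting subrings and ideals go back to Grunewald, Segal and Smith~\cite{GSS}. Voll~\cite{V10,V19} showed, in great generality, that their Euler factors are symmetric under $p\to p^{-1}$. The same symmetry appears as the self-reciprocity of generalized Igusa functions~\cite{CSV}, of Hall--Littlewood--Schubert series~\cite{MV}, and of their common generalization due to Adin and Bauer~\cite{AB}.

Voll's theorems omit the primes at which a certain resolution of singularities has bad reduction. Any prime is bad for a suitable ring of rank $3$, and the functional equation can be false there. The best studied bad primes are those that ramify in a number field. For the Heisenberg Lie ring over a number ring, Schein and Voll conjectured a modified functional equation \cite[Conjecture~1.4]{SV1} and proved some cases of it~\cite{SV2}. Carnevale, Schein and Voll reported computations of Bauer for further Lie rings, and asked how the structure of a Lie ring governs its Euler factors at ramified primes \cite[Remark~1.5]{CSV}.

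Our aim is to find the form that reciprocity takes at bad primes. We prove a functional equation that needs no assumption on the reduction of the ring (Theorem~\ref{t:main}), and we determine the functional equation at ramified primes (Theorem~\ref{t:ideals}). The substitution $p\to p^{-1}$ amounts to changing the sign of the residue degree of an extension of scalars. At a bad prime, one must change the sign of the ramification index as well.

Write $\NN=\{1,2,\dots\}$ and $\NN_0=\NN\cup\{0\}$.

\begin{defn}\label{d:Z}
Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\oo$, a fixed uniformizer $\pi$, and residue field $\FF_q$.
\begin{enumerate}[label=(\alph*)]
\item For $e,f\in\NN$, let $K_{e,f}$ be obtained from the unramified extension of $K$ of degree $f$ by adjoining a root $\Pi$ of $\Pi^e=\pi$. Let $\oo_{e,f}$ be its ring of integers. For real $s$, put $Q\coloneqq q^f$ and $T\coloneqq Q^{-s}$.
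\item An \emph{$\oo$-algebra of rank $n$} is a free $\oo$-module $L$ of rank $n$ with an arbitrary bilinear product. For $s>n$, put
\[
Z_L(e,f)\coloneqq\sum_\Lambda |L\otimes\oo_{e,f}:\Lambda|^{-s},
\]
where $\Lambda$ runs over the $\oo_{e,f}$-subalgebras of finite index.
\end{enumerate}
\end{defn}

Thus $Z_L(1,1)$ is the usual local subalgebra zeta function of $L$.

\begin{defn}\label{d:regular}
A function $Z\colon\NN^2\to\CC$ is \emph{regular} if it has a finite expression
\[
Z(e,f)=\frac{\sum_j c_j(e)\,\alpha_j^f\,\beta_j^{ef}}{\prod_k(1-\gamma_k^f)}
\]
with quasi-polynomials $c_j$, numbers $\alpha_j\in\CC^\times$, and positive reals $\beta_j$ and $\gamma_k\ne1$. The expression then defines $Z(e,f)$ for all integers $e$ and $f\ne0$.
\end{defn}

The extended values depend only on $Z$; see Lemma~\ref{l:unique}.

\begin{example}
Let $L$ be the Lie algebra with basis $x,y,z$, where $[x,y]=\pi z$ and $z$ is central. A sublattice is a subalgebra if and only if its intersection with the centre has colength at most $e+k$, where $k$ is the colength of its image modulo the centre. Summing gives (compare~\cite{KV})
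\[
Z_L(e,f)=\frac1{1-Q^2T}\left(\frac1{(1-T)(1-QT)}-\frac{(Q^2T)^{e+1}}{(1-Q^2T^2)(1-Q^3T^2)}\right).
\]
Inverting $Q$ and $T$ multiplies the two summands by different factors, so Voll's equation fails. If $e$ is also replaced by $-e$, both summands are multiplied by $-Q^3T^3$.
\end{example}

There is a similar function $Z_{L,B}$, counting the sublattices invariant under a \emph{homogeneous system} $B$ of nilpotent operators. Such a system has a numerical invariant $\kappa$; the details are in Definition~\ref{d:hom}. We can now state the main theorem.

\begin{theorem}[Reciprocity with arbitrary reduction]\label{t:main}
For every $n\in\NN$ there is a number $p_0(n)$ such that the following hold whenever $p>p_0(n)$.
\begin{enumerate}[label=(\alph*)]
\item For every $\oo$-algebra $L$ of rank $n$, the function $Z_L$ is regular and
\[
Z_L(-e,-f)=(-1)^nQ^{\binom n2}T^{n}\cdot Z_L(e,f).
\]
\item For every homogeneous system $(L,B)$ of rank $n$, the function $Z_{L,B}$ is regular and
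\[
Z_{L,B}(-e,-f)=(-1)^nQ^{\binom n2}T^{n+\kappa}\cdot Z_{L,B}(e,f).
\]
\end{enumerate}
\end{theorem}

At good primes these functions do not depend on $e$, and one recovers Voll's theorems. As motivation, picture the subalgebras as the vertices in a polyhedral region of the Bruhat--Tits building. Ramified base change dilates the region by $e$, and at a good prime the region is a cone. So Theorem~\ref{t:main} relates to Voll's theorems as Ehrhart--Macdonald reciprocity for polytopes relates to Stanley's reciprocity for cones~\cite{BS}.

The second result is a functional equation in the usual sense. It concerns the nilpotent Lie rings $\cL$ that satisfy Voll's homogeneity condition (Definition~\ref{d:hom}). All Lie rings of class two and all non-abelian free nilpotent Lie rings are homogeneous. Here $\kappa=\sum_{j\ge1}\rk(\cL/Z_j(\cL))$, where $Z_j(\cL)$ is the upper central series. We write $\zeta^\triangleleft_{\cL\otimes\mathcal O_E,p}(s)$ for the series counting the ideals of $p$-power index in the Lie ring $\cL\otimes\mathcal O_E$; these need not be $\mathcal O_E$-modules.

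\begin{theorem}[Reciprocity at ramified primes]\label{t:ideals}
Let $\cL$ be a homogeneous nilpotent Lie ring of rank $n$, and let $p$ be outside a finite set of primes that depends only on $\cL$. Let $E$ be any number field, of degree $m$, and let $p\mathcal O_E=\mathfrak p_1^{e_1}\cdots\mathfrak p_g^{e_g}$, with residue degrees $f_1,\dots,f_g$. Then
\[
\zeta^\triangleleft_{\cL\otimes\mathcal O_E,p}(s)\Big|_{p\to p^{-1}}
=(-1)^{mn}\,p^{\binom{mn}2-\left(mn+\kappa\sum_i f_i(2e_i-1)\right)s}\cdot\zeta^\triangleleft_{\cL\otimes\mathcal O_E,p}(s).
\]
\end{theorem}

Wild ramification is allowed, and the Euler factors need not be rational functions of $p$ and $p^{-s}$. The structure of $\cL$ enters the correction for ramification only through $\kappa$. For the Heisenberg ring, where $n=3$ and $\kappa=2$, the factor is the one predicted in~\cite{SV1}.

The proof of Theorem~\ref{t:main} combines the duality argument of Denef and Meuser~\cite{DM} with weak toroidalization~\cite{AK,ADK}, whose use for $p$-adic points in families is due to Denef~\cite{D16}. In residue characteristic zero, a related duality for motivic zeta functions was found by Bittner~\cite{Bi}. The main ingredient of Theorem~\ref{t:ideals} is an elementary reciprocity for submodules of finite modules.

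Section~\ref{s:prelim} collects some tools. Section~\ref{s:def} expresses the zeta functions as integrals, and reduces Theorem~\ref{t:main} to Theorem~\ref{t:integral}. Section~\ref{s:special} treats several specializations, including orders in number fields. Theorem~\ref{t:integral} is proved in Section~\ref{s:proof}, and Theorem~\ref{t:ideals} in Section~\ref{s:ideals}. Section~\ref{s:further} discusses the primes that remain.

\section{Preliminaries}\label{s:prelim}

\subsection{Negative arguments}

Sums and products of regular functions are regular.

\begin{lemma}\label{l:unique}
Suppose that an expression as in Definition~\ref{d:regular} vanishes for all positive $e$ and $f$ in two given residue classes. Then it vanishes for all integers $e$ and $f\ne0$ in these classes.
\end{lemma}

\begin{proof}
Fix one variable. As the other runs through a residue class, the numerator satisfies a linear recurrence with nonzero characteristic roots, and such a recurrence can be run backwards. Apply this first to $f$ and then to $e$.
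\end{proof}

\begin{defn}\label{d:inversion}
Let $\zeta(s)$ be a zeta function of a $\ZZ_p$-algebra, and let $\zeta^{(f)}(s)$ be the corresponding function over the unramified extension of degree $f$. Let $s$ be large, and suppose that $\zeta^{(f)}(s)$ is given by a regular expression in $f$, for all positive $f\equiv-1$ modulo some integer. Then $\zeta(s)|_{p\to p^{-1}}$ denotes the value of this expression at $f=-1$.
\end{defn}

This is well defined by Lemma~\ref{l:unique}. It is the customary operation, which inverts $p$ and all Frobenius eigenvalues in an explicit formula; see \cite{DM,V10,Ro}.

\subsection{Sums over lattices}

Let $K'$ be a $p$-adic field with ring of integers $\OO$ and residue field $\FF_Q$. Its valuation $v$ has image $\ZZ$, its absolute value is $|x|=Q^{-v(x)}$, and $\OO$ has measure $1$. For a tuple or matrix, $v$ denotes the least valuation of an entry and $\|\cdot\|=Q^{-v(\cdot)}$. The measure of $\GL_n(\OO)$ is $\Gamma_n(Q)\coloneqq\prod_{i=1}^n(1-Q^{-i})$, and
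\begin{equation}\label{e:Gamma}
\Gamma_n(Q^{-1})=(-1)^nQ^{\binom{n+1}2}\Gamma_n(Q).
\end{equation}

Let $\Theta$ be a $j$-dimensional torus of diagonal $n\times n$ matrices, such that the entries in rows $i_1,\dots,i_j$ form a basis of its characters. Let $U$ be the affine space, of dimension $n^2-j$, of matrices $g$ with $g_{i_11}=\dots=g_{i_j1}=1$.

\begin{lemma}\label{l:slice}
For every function $\Phi\ge0$ on the set of full $\OO$-lattices in $K'^n$,
\[
\sum_\Lambda\Phi(\Lambda)=\frac{(1-Q^{-1})^j}{\Gamma_n(Q)}\int_{U(K')}\ \sum_{\theta\in\Theta(K')/\Theta(\OO)}\Phi(\theta g\OO^n)\,|\det g|^{-n}\,dg .
\]
\end{lemma}

\begin{proof}
The left side is $\Gamma_n(Q)^{-1}$ times the integral of $\Phi(g\OO^n)$ against the Haar measure $|\det g|^{-n}dg$ of $\GL_n(K')$. Almost every matrix is uniquely a product $\theta g$ with $g\in U(K')$. In these coordinates the Haar measure is $\prod_k|d\theta_{i_k}/\theta_{i_k}|\cdot|\det g|^{-n}dg$, and $\Theta(\OO)$ has measure $(1-Q^{-1})^j$.
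\end{proof}

\subsection{Cones}

Let $\Xi\subset\RR^h$ be a translate of $\ZZ^h$ with $\Xi=-\Xi$. Call a function $\psi(z;q,t)$ on $\Xi$ \emph{quasi-monomial} if, on each coset of some finite index sublattice, it is a finite sum of terms $c(q,t)q^{\ell_1(z)}t^{\ell_2(z)}$. Here $c$ is a rational function and $\ell_1,\ell_2$ are affine and integer-valued. We use Stanley's reciprocity in the shifted form of Beck and Sottile~\cite{BSo}.

\begin{lemma}\label{l:cone}
Let $C\subset\RR^h$ be a rational simplicial cone of dimension $h$, and suppose that the boundaries of $\pm z_0+C$ avoid $\Xi$. Let $\psi$ be quasi-monomial, and suppose that its terms tend to zero along the edges of $C$ for $q>1$ and small $t>0$. Then $\Sigma(q,t)\coloneqq\sum_{z\in\Xi\cap(z_0+C)}\psi(z;q,t)$ is a rational function, and
\[
\Sigma(q^{-1},t^{-1})=(-1)^h\sum_{z\in\Xi\cap(-z_0+C)}\psi(-z;q^{-1},t^{-1}).
\]
\end{lemma}

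\begin{proof}
Choose generators $g_1,\dots,g_h$ of $C$ in the sublattice, and let $P$ be the parallelepiped they span. The sum of a monomial $x^z$ over a coset in $z_0+C$ equals its sum over $z_0+P$ divided by $\prod_j(1-x^{g_j})$. Invert $x$, and note that $z\mapsto\sum_jg_j-z$ maps $z_0+P$ onto $-z_0+P$.
\end{proof}

\subsection{Log smooth families}

A \emph{log smooth family} over $\QQ$ or $\ZZ[1/N]$ is a morphism $\varphi\colon X\to S$ of smooth proper schemes, with relative strict normal crossings divisors $D=\bigcup D_i\subset X$ and $C=\bigcup C_j\subset S$. We require that $\varphi^{-1}(C)\subseteq D$, and that $\varphi^*\Omega^1_S(\log C)\to\Omega^1_X(\log D)$ is injective on the fibre at every point of $X$. The cokernel is then a vector bundle; denote its determinant by $\mathcal K$. Toroidal morphisms in characteristic zero satisfy these requirements, so we have the following.

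\begin{theorem}[{Weak toroidalization \cite[Theorem~1.1]{ADK}}]\label{t:ADK}
Let $X_0\to S_0$ be a dominant morphism of integral projective varieties over $\QQ$, and let $Z\subsetneq X_0$ be closed. There is a log smooth family $X\to S$, with compatible proper birational morphisms $X\to X_0$ and $S\to S_0$, such that $X\setminus D$ maps isomorphically onto an open subset of $X_0\setminus Z$.
\end{theorem}

\section{Main definitions and their integral interpretations}\label{s:def}

\subsection{Reciprocity for integrals}

Let $\bh_1,\dots,\bh_l$ be nonzero tuples of polynomials in $K[x_1,\dots,x_d]$, and let $s_1,\dots,s_l\in\RR$. Put
\[
J(e,f)\coloneqq\int_{K_{e,f}^d}\ \prod_{j=1}^l\|\bh_j(x)\|^{s_j}\,dx,
\]
with the absolute value and measure of $K_{e,f}$. Say that $J$ has \emph{complexity at most $\Delta$} if $d$, the total number of polynomials, and their degrees are all at most $\Delta$. The coefficients are unrestricted.

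\begin{theorem}[Integral reciprocity]\label{t:integral}
Suppose that $J$ has complexity at most $\Delta$, that $p$ is sufficiently large in terms of $\Delta$, and that $J(e,f)<\infty$ for all $e,f\in\NN$. Then $J$ is regular and
\[
J(-e,-f)=Q^d\cdot J(e,f).
\]
\end{theorem}

We postpone the proof to Section~\ref{s:proof}, and first deduce Theorem~\ref{t:main}. The idea of summing over torus orbits of lattices is taken from \cite{V10,V19}.

\subsection{Subalgebras}\label{ss:sub}

Identify $L$ with $\oo^n$. For an invertible matrix $g$ with columns $g_1,\dots,g_n$, put
\[
\phi_0(g)\coloneqq\min_{i,j}v\bigl(g^{-1}(g_i\cdot g_j)\bigr),\qquad \phi(g)\coloneqq\min\{\phi_0(g),v(g)\}.
\]
The lattice spanned by $g$ is closed under the product if and only if $\phi_0(g)\ge0$. It is a subalgebra of $L\otimes\oo_{e,f}$ if and only if $\phi(g)\ge0$.

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
Multiplying $g$ by a scalar $y$ adds $v(y)$ to $\phi(g)$. Lemma~\ref{l:slice}, for the torus of scalars, therefore gives
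\[
Z_L(e,f)=\frac{1-Q^{-1}}{\Gamma_n(Q)(1-T^n)}\int_{U(K_{e,f})}T^{\,v(\det g)-n\phi(g)}\,|\det g|^{-n}\,dg .
\]
By Cramer's rule, $\phi(g)+v(\det g)$ is the valuation of a tuple of polynomials of degree $n+1$. So the complexity of the integral is bounded in terms of $n$. It converges for $s>n$, since the sum over all sublattices does. Changing the signs of $e$ and $f$ multiplies the integral by $Q^{n^2-1}$. By~\eqref{e:Gamma}, it multiplies the factor in front by $(-1)^nQ^{1-\binom{n+1}2}T^n$.
\end{proof}

\begin{remark}\label{r:all}
If the product is nonzero, the same proof applies with $\phi_0$ in place of $\phi$. So Theorem~\ref{t:main}(a) also holds for the sum of $T^{v(\det g)}$ over \emph{all} multiplicatively closed lattices in $L\otimes K_{e,f}$, provided that this sum is finite for all $e,f$.
\end{remark}

\subsection{Homogeneous systems}\label{ss:hom}

The following is adapted from \cite[Condition~1.1]{V19}.

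\begin{defn}\label{d:hom}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A \emph{homogeneous system} over $\oo$ is a free module $L=L_1\oplus\dots\oplus L_c$, with $c\ge2$ nonzero summands, and finitely many endomorphisms $B_k$. We require that $B_kL_j\subseteq L_{j+1}$, where $L_{c+1}=0$, and that the common kernel of the $B_k$ on $L/\pi L$ is $L_c/\pi L_c$. Put $\kappa\coloneqq\sum_j(c-j)\rk L_j$. Define $Z_{L,B}(e,f)$ as in Definition~\ref{d:Z}, summing over the sublattices invariant under all the $B_k$.
\item A Lie ring $\cL$, free of finite rank over $\ZZ$, is \emph{homogeneous} if $\cL\otimes\QQ=V_1\oplus\dots\oplus V_c$ with $c\ge2$ nonzero summands, where $V_c$ is the centre and the associative algebra (without unit) generated by $\ad(\cL\otimes\QQ)$ has generators $B_k$ with $B_kV_j\subseteq V_{j+1}$.
\end{enumerate}
\end{defn}

For example, a Lie algebra of class two over $\oo$ gives a homogeneous system whenever its centre does not grow upon reduction modulo $\pi$. The invariant sublattices are then the ideals.

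Let $(L,B)$ be a homogeneous system of rank $n$, with a basis adapted to the decomposition. Let $\OO$ be a finite extension of $\oo$. To a lattice $M=g\OO^n$ we attach three kinds of invariants:
\begin{itemize}
\item $w\coloneqq v(\det g)$;
\item $b\coloneqq v(\mathrm{pr}_c\,g)$, where $\mathrm{pr}_c$ is the projection onto the last summand;
\item the valuations $\nu_1\ge\dots\ge\nu_r$ of the nonzero elementary divisors of the block row matrix $(g^{-1}B_kg)_k$. Here $r=\rk\sum_kB_kL\ge1$.
\end{itemize}
Clearly $M$ is invariant if and only if $\nu_r\ge0$. The map $x\mapsto(\mathrm{pr}_c\,Wx)_W$, where $W$ runs over the words in the $B_k$ of length $0,\dots,c-1$, is injective modulo $\pi$. Hence an invariant lattice lies in $L\otimes\OO$ if and only if $b\ge0$.

Let $\Theta$ be the torus of elements $\theta(x,y)$ acting on $L_j$ by $x^{c-j}y$. Then $\theta^{-1}B_k\theta=xB_k$. So $\theta(x,y)$ adds $v(x)$ to each $\nu_a$, adds $v(y)$ to $b$, and adds $\kappa v(x)+nv(y)$ to $w$. The functions
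\[
w^0\coloneqq w-\kappa\nu_r-nb,\qquad \nu^0_a\coloneqq\nu_a-\nu_r
\]
are therefore $\Theta$-invariant. For any function $\Psi\ge0$, Lemma~\ref{l:slice} gives the following formula for a sum over the invariant sublattices of $L\otimes\OO$:
\begin{equation}\label{e:refined}
\sum_M\Psi(w,\nu)=\frac{(1-Q^{-1})^2}{\Gamma_n(Q)}\int_{U}\ \sum_{\mu,b\ge0}\Psi\bigl(w^0+\kappa\mu+nb,\ (\nu_a^0+\mu)_a\bigr)\,|\det g|^{-n}\,dg .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
Replacing the $B_k$ by a basis of their span, we may assume that there are at most $n^2$ of them. Taking $\Psi=T^w$ in~\eqref{e:refined} gives
\[
Z_{L,B}(e,f)=\frac{(1-Q^{-1})^2}{\Gamma_n(Q)(1-T^\kappa)(1-T^n)}\int_{U(K_{e,f})}T^{w^0}|\det g|^{-n}\,dg .
\]
Apply~\eqref{e:Gamma}, and Theorem~\ref{t:integral} with $d=n^2-2$.
\end{proof}

\section{Specializations}\label{s:special}

\subsection{Good reduction}

Fix a ring over $\ZZ$. For almost all $p$, Denef's formula~\cite{D87} shows that the integrals above depend only on the residue field, hence not on $e$. Theorem~\ref{t:main} then becomes the functional equations of \cite[Theorem~A]{V10} and \cite[Theorem~1.2]{V19}. For the zero product, $Z_L$ is a specialization of the classical Igusa function, the most basic of the skew Hall--Littlewood--Schubert series of~\cite{AB}.

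\subsection{Igusa's local zeta function}

The next statement was proved by Denef and Meuser~\cite{DM} under a good reduction hypothesis.

\begin{corollary}
Let $h\in\oo[x_0,\dots,x_d]$ be a nonzero form of degree $k$. For $s>0$ put $Z_h(e,f)\coloneqq\int_{\oo_{e,f}^{d+1}}|h|^s\,dx$. If $p$ is sufficiently large in terms of $d$ and $k$, then $Z_h$ is regular and $Z_h(-e,-f)=T^kZ_h(e,f)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:integral} to
\[
Z_h(e,f)=\frac{1-Q^{-1}}{1-Q^{-d-1}T^k}\int_{K_{e,f}^d}|h(1,x)|^s\,\|(1,x)\|^{-ks-d-1}\,dx.\qedhere
\]
\end{proof}

\subsection{Orders in number fields}

When the dependence on $e$ is periodic, the variable $e$ can be eliminated. Let $K=\QQ_p$, and let $A$ be an \'etale $K$-algebra of degree $m<p$, with maximal order $R$. Put $\eta_A(s)\coloneqq\sum_\Lambda|R:\Lambda|^{-s}$, summing over the orders $\Lambda\ni1$ of $A$. For $A=E\otimes\QQ_p$, this is the Euler factor of the series counting orders in the number field $E$.

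Since $A$ is tamely ramified, it has the form
\[
A=\prod_iK_{1,f_i}[x]/(x^{e_i}-c_i\pi)
\]
with units $c_i$ of $\oo_{1,f_i}$. Let $A^*$ be the algebra obtained by inverting every $c_i$. Both algebras have discriminant exponent $\delta=\sum_if_i(e_i-1)$.

\begin{corollary}\label{c:orders}
If $m\ge3$ and $p$ is sufficiently large in terms of $m$, then
\[
\eta_A(s)\big|_{p\to p^{-1}}=(-1)^{m-1}p^{\binom{m-1}2-(m-1+\delta)s}\cdot\eta_{A^*}(s).
\]
\end{corollary}

If all $e_i\le2$, then $A^*\cong A$. The same is true, for a suitable choice of $\pi$, if $A$ is a totally ramified field. For $m=3$ the corollary can be checked against the formula of Datskovsky and Wright~\cite{DW}: in the totally ramified case $\eta_A(s)=(1-p^{-s})^{-1}(1-p^{1-3s})^{-1}$, and the factor is $p^{1-4s}$.

\begin{proof}
Let $\tau=\mathrm{Tr}/m$. Give $L\coloneqq R\cap\ker\tau$ the product $x*y=xy-\tau(xy)$. Every order of $A\otimes K_{e,f}$ has the form $\oo_{e,f}\oplus\Lambda_0$, where $\Lambda_0\subset L\otimes K_{e,f}$ is a lattice closed under $*$. Conversely, associativity gives
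\[
\tau(xy)z-\tau(yz)x=x*(y*z)-(x*y)*z
\]
for $x,y,z$ of trace zero. Take $x$ and $z$ to be distinct basis vectors of a lattice $\Lambda_0$ closed under $*$. It follows that $\tau(xy)\in\oo_{e,f}$ for all $y\in\Lambda_0$, so $\oo_{e,f}\oplus\Lambda_0$ is an order. The identity also shows that $*$ is nonzero.

If $g$ spans $\Lambda_0$, the order has discriminant exponent $e\delta+2v(\det g)$. Let $H(e,f)$ be the sum of $T^{v(\operatorname{disc}\Lambda)/2}$ over all orders $\Lambda$ of $A\otimes K_{e,f}$. It is finite for $s>m$, since every order lies in the maximal one. The factor $T^{e\delta/2}$ is unchanged when $e$ and $f$ both change sign. By Remark~\ref{r:all}, $H$ is regular and
\begin{equation}\label{e:H}
H(-e,-f)=(-1)^{m-1}Q^{\binom{m-1}2}T^{m-1}H(e,f).
\end{equation}

Let $e\equiv\pm1$ modulo $\prod_ie_i$, say $e=\pm1+j_ie_i$. In the $i$-th factor of $A\otimes K_{e,f}$, the element $(x/\Pi^{j_i})^{\pm1}$ is an $e_i$-th root of $c_i^{\pm1}\Pi$. So $A\otimes K_{e,f}$ is described over $K_{e,f}$ by the same residue data (\'etale $\FF_Q$-algebras, units in them, and the $e_i$) as $A\otimes K_{1,f}$, respectively $A^*\otimes K_{1,f}$, is over $K_{1,f}$.

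We now use the specialization principle of Cluckers and Loeser \cite[\S9]{CL}. Consider an integral that is definable in the Denef--Pas language, with parameters in the residue field and value group. It takes the same values over any two local fields with the same residue field, if the residue characteristic is large. The number of orders of a given index is such an integral, taken over the matrices $g$ and over the lifts of the residue data. Hence
\[
H(e,f)=T^{\delta/2}\eta_A^{(f)}\quad(e\equiv1),\qquad H(e,f)=T^{\delta/2}\eta_{A^*}^{(f)}\quad(e\equiv-1).
\]
By Lemma~\ref{l:unique} these identities persist for negative arguments. Now take $e=-1$ and $f=1$ in~\eqref{e:H}.
\end{proof}

\section{Proof of reciprocity}\label{s:proof}

Lemmas~\ref{l:mobius} and~\ref{l:simplex} are elementary. Lemma~\ref{l:model} supplies a geometric model for the integral $J$, and Lemma~\ref{l:formula} evaluates $J$ in this model. Theorem~\ref{t:integral} then follows from Poincar\'e duality.

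\subsection{Two elementary reciprocities}

The first lemma plays the role that the inversion of the zeta matrix plays in~\cite{AB}. The computation goes back to~\cite{DM}.

\begin{lemma}\label{l:mobius}
Let $I$ range over an upward closed family of subsets of a finite set. Let $b_I^\circ(f)$ be functions of $f\in\ZZ$. Put $b_I\coloneqq\sum_{I'\supseteq I}b^\circ_{I'}$ and $u_I\coloneqq(Q-1)^{|I|}b_I^\circ$. If $b_I(-f)=Q^{|I|-h}b_I(f)$ for all $I$, then
\[
u_I(-f)=Q^{-h}\sum_{I'\supseteq I}(-1)^{|I'|}u_{I'}(f).
\]
\end{lemma}

\begin{proof}
By inclusion--exclusion and the binomial theorem,
\[
b_I^\circ(-f)=\sum_{I\subseteq I''\subseteq I'}(-1)^{|I''\setminus I|}Q^{|I''|-h}b_{I'}^\circ(f)
=Q^{|I|-h}\sum_{I'\supseteq I}(1-Q)^{|I'\setminus I|}b^\circ_{I'}(f).
\]
Multiply by $(Q^{-1}-1)^{|I|}$.
\end{proof}

The second is a weighted Ehrhart--Macdonald reciprocity. Let $I$ be a finite set, let $0\ne A\in\NN_0^I$, and let $v_0\in\NN$. Let $\rho_i>0$ for $i\in I$, with $\rho_i<1$ whenever $A_i=0$. Put
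\begin{equation}\label{e:S}
S_I(e,f)\coloneqq\sum_{k\in\NN^I,\ A\cdot k=ev_0}\ \prod_{i\in I}\rho_i^{fk_i},
\end{equation}
and let $\overline S_I(e,f)$ be the corresponding sum over $k\in\NN_0^I$.

\begin{lemma}\label{l:simplex}
The function $S_I$ is regular, and $S_I(-e,-f)=(-1)^{|I|-1}\overline S_I(e,f)$ for $e,f\in\NN$.
\end{lemma}

\begin{proof}
For integers $e$ and $f\ne0$, put
\[
\Phi_f(z)\coloneqq\prod_{i\in I}\frac{\rho_i^fz^{A_i}}{1-\rho_i^fz^{A_i}},\qquad
r(e,f)\coloneqq-\sum_{z_0\in\CC^\times}\Res_{z_0}\Bigl(z^{-ev_0}\Phi_f(z)\frac{dz}z\Bigr).
\]
For $e,f\ge1$ there is no residue at infinity. So $r(e,f)$ is the coefficient of $z^{ev_0}$ in $\Phi_f$, which is $S_I(e,f)$.

The poles in $\CC^\times$ are the points $\zeta\rho_i^{-f/A_i}$ with $A_i\neq0$ and $\zeta^{A_i}=1$. Which of them coincide does not depend on $f$. Near such a point put $z=\zeta\rho_i^{-f/A_i}\exp(y)$. The $j$-th factor of $\Phi_f$ becomes $\xi\exp(A_jy)/(1-\xi\exp(A_jy))$, where $\xi=\zeta^{A_j}\gamma^f$ and $\gamma=\rho_j\rho_i^{-A_j/A_i}$. Its Laurent coefficients in $y$ are constants if $\gamma=1$. Otherwise they are polynomials in $(1-\xi)^{-1}$, which is regular because $1-\xi$ divides $1-\gamma^{A_if}$. Thus $r(e,f)$ is given by one regular expression for all $e$ and all $f\ne0$.

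Finally, $\Phi_{-f}(1/z)=(-1)^{|I|}\prod_i(1-\rho_i^fz^{A_i})^{-1}$, and $z\mapsto1/z$ changes the sign of $dz/z$. Hence $r(-e,-f)=(-1)^{|I|-1}\overline S_I(e,f)$.
\end{proof}

\subsection{A model for the integral}

\begin{lemma}\label{l:model}
For every $\Delta$ there is $N\in\NN$ with the following property. If $p\nmid N$ and $J$ has complexity at most $\Delta$, then there are a log smooth family $\varphi\colon X\to S$ over $\ZZ[1/N]$, a point $a\in S(\oo)$, and real numbers $\sigma_i$ such that:
\begin{enumerate}[label=(\alph*)]
\item the $K$-point $a_K$ lies outside $C$, and the fibre of $X\setminus D$ over it is a dense open subset of $\mathbb A^d_K$;
\item over every $K_{e,f}$, the measure $\prod_j\|\bh_j\|^{s_j}dx$ on this fibre is $\prod_i|z_i|^{\sigma_i}|\omega|$. Here $z_i$ is an equation of $D_i$ and $\omega$ is a generator of $\mathcal K$, both taken near the reduction of the point in question;
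\item the reduction $\bar a\in S(\FF_q)$ lies on exactly one of the $C_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of the $\bh_j$ form a $K$-point of one of finitely many affine spaces over $\QQ$. By Noetherian induction it suffices, given an integral closed subvariety $W$ of such a space, to treat the points of some dense open subset $W^\circ\subseteq W$. We may assume that no tuple $\bh_j$ vanishes identically on $\mathbb A^d\times W$.

Let $S_0$ be the projective closure of $W$. Let $X_0$ be a blow-up of $\mathbb P^d\times S_0$ on which the fractional ideals generated by the tuples $\bh_j$ are invertible. Let $Z$ be the union of their divisors, the exceptional locus, and the preimage of the complement of $\mathbb A^d\times W$. Apply Theorem~\ref{t:ADK}. Then $X^\circ\coloneqq X\setminus D$ is open in $\mathbb A^d\times W$. The surjection $\Omega^1_{X^\circ/W}\to\Omega^1_{X^\circ/S}$ of vector bundles of rank $d$ is an isomorphism, so $dx_1\wedge\dots\wedge dx_d$ generates $\mathcal K$ on $X^\circ$. Thus the divisors of this form and of the fractional ideals are integer combinations of the $D_i$. All of this spreads out over some $\ZZ[1/N]$.

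Choose $W^\circ$ so that, over $W^\circ$, the map $S\to S_0$ is an isomorphism, $C$ is empty, and $X^\circ$ has nonempty fibres. A point of $W^\circ(K)$ extends to $a\in S(\oo)$ by properness, and (a) and (b) hold.

It remains to arrange (c) without changing $N$. Multiply $X$ and $S$ by $\mathbb P^1$, add the divisors over $0\in\mathbb P^1$ to the boundaries, and replace $a$ by $(a,\pi)$. Now $\bar a\in C$. Let $v_j$ be the valuation at $a$ of a local equation of $C_j$. If $v_1,v_2>0$, blow up $C_1\cap C_2$ and lift $a$. This replaces $v_1,v_2$ by $\min(v_1,v_2)$ and $|v_1-v_2|$, so $\sum_jv_j$ decreases and stays positive.

The ideal of $C_1\cap C_2$ pulls back to the sum of the ideals of two divisors supported on $D$. Such an ideal becomes invertible after finitely many blow-ups of intersections of two boundary divisors, by a procedure that depends only on the multiplicities and the pattern of intersections~\cite{Go}. After these blow-ups, $\varphi$ lifts to the new base. At each step we take the full preimage of the boundary as the new boundary. A blow-up of this kind preserves smoothness and normal crossings over $\ZZ[1/N]$, is an isomorphism off the boundary, and pulls back the bundle of logarithmic forms isomorphically. So we again have a log smooth family satisfying (a) and (b). After finitely many rounds, (c) holds.
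\end{proof}

Fix such a model. Choose \'etale coordinates $(\tau,\tau')$ on $S_\oo$ at $\bar a$, where $\tau$ is an equation of $C$ and $\tau'$ is a tuple vanishing at $a$. Write $\tau(a)=c\pi^{v_0}$ with $c\in\oo^\times$ and $v_0\ge1$. Near each point of $\varphi^{-1}(\bar a)$ we have
\[
\tau=\varepsilon\prod_iz_i^{A_i},
\]
where $\varepsilon$ is a unit and the $A_i\in\NN_0$ do not depend on the point. Call a set $I$ of indices \emph{vertical} if $A_i>0$ for some $i\in I$. For vertical $I$, put
\[
Y_I\coloneqq\varphi^{-1}(\bar a)\cap\bigcap_{i\in I}D_i,\qquad Y_I^\circ\coloneqq Y_I\setminus\bigcup_{i\notin I}D_i .
\]
The sets $Y_I^\circ$ partition $\varphi^{-1}(\bar a)$.

At a point of $Y_I^\circ$, the forms $d\tau/\tau$ and $d\tau'$ are independent in the fibre of $\Omega^1_X(\log D)$. The forms $d\tau'$ have no residues, so they are independent on $\bigcap_{i\in I}D_i$. Hence $(z_i)_{i\in I}$ and $\tau'$ extend to a system of \'etale coordinates, by a tuple $y$ of length $d+1-|I|$. It follows that each $Y_I$ is smooth and proper over $\FF_q$, of pure dimension $d+1-|I|$. Moreover, the remaining $D_i$ cut out a strict normal crossings divisor on it.

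\begin{lemma}\label{l:formula}
Put $\rho_i\coloneqq q^{-\sigma_i}$, and let $M_I$ be the prime-to-$p$ part of $\gcd_{i\in I}A_i$. Then
\[
J(e,f)=Q^{-d}\sum_{I}(Q-1)^{|I|-1}S_I(e,f)\sum_{\bar x\in Y_I^\circ(\FF_Q)}\#\{\xi\in\FF_Q^\times:\xi^{M_I}=\bar c/\varepsilon(\bar x)\},
\]
where $I$ runs over the vertical sets with $Y_I\neq\varnothing$, and $z_i=1$ for $i\notin I$ near $\bar x$.
\end{lemma}

\begin{proof}
Write $\OO=\oo_{e,f}$. By properness, we are integrating over the points of $X(\OO)$ above $a$. Consider those that reduce to $\bar x\in Y_I^\circ(\FF_Q)$. In the coordinates $(z,\tau',y)$ they are given by $\tau'=0$ and $\tau=c\Pi^{ev_0}$. Write $z_i=\Pi^{k_i}\xi_i$ with $k_i\ge1$ and $\xi_i\in\OO^\times$. The second equation becomes
\[
A\cdot k=ev_0,\qquad \varepsilon\prod_{i\in I}\xi_i^{A_i}=c .
\]
Fix such a $k$, and fix residues $\bar\xi_i$ satisfying the last equation modulo $\Pi$. Then $(\xi,y)$ ranges over a translate of $(\Pi\OO)^{d+1}$. Modulo $\Pi$, the logarithmic differential of $\varepsilon\prod\xi_i^{A_i}$ is
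\[
\sum_iA_i\frac{d\xi_i}{\xi_i}+\sum_j\frac{\partial\log\varepsilon}{\partial y_j}(\bar x)\,dy_j .
\]
This is nonzero, because $d\tau/\tau$ is independent of $d\tau'$. By Hensel's lemma, one coordinate with nonzero coefficient is determined by the other $d$, which are arbitrary. The wedge product of the corresponding $d$ forms $dz_i/z_i$ and $dy_j$ generates $\mathcal K$. So the set of solutions has $|\omega|$-measure $Q^{-d}$, and $\prod_i|z_i|^{\sigma_i}=\prod_i\rho_i^{fk_i}$ on it.

Finally, a change of basis of the torus $(\FF_Q^\times)^I$ turns $\prod_i\bar\xi_i^{A_i}$ into a power of one coordinate, with exponent $\gcd_{i\in I}A_i$. Since $p$-th powers permute $\FF_Q^\times$, this gives the stated number of residues $\bar\xi$.
\end{proof}

Every nonempty $Y_I$ contributes to $J(e,f)$ for suitable $e$ and $f$. Since $J$ is finite, it follows that $\rho_i<1$ whenever $i\in I$ and $A_i=0$. Thus Lemma~\ref{l:simplex} applies.

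\subsection{Proof of integral reciprocity}

\begin{proof}[Proof of Theorem~\ref{t:integral}]
For $M$ prime to $p$, let $\mathcal I_M\coloneqq\{i:M\mid A_i\}$. For vertical $I\subseteq\mathcal I_M$, let $Y_{I,M}$ be the complement in $Y_I$ of the divisors $D_i$ with $i\notin\mathcal I_M$. On this set take $z_i=1$ for $i\notin\mathcal I_M$. Changing the other $z_i$ by units changes $\varepsilon$ by the $M$-th power of a monomial in these units. So the equations $\xi^M=\bar c/\varepsilon$ glue to a $\mu_M$-torsor over $Y_{I,M}$.

Fix a prime $\ell\ne p$, and consider the direct image of $\QQ_\ell$ from this torsor. Let $\mathcal F_M$ be the summand on which $\mu_M$ acts through faithful characters. The set of faithful characters is stable under all automorphisms of $\mu_M$. Hence $\mathcal F_M$ is a lisse sheaf defined over $\FF_q$, and it is self-dual. The cardinality in Lemma~\ref{l:formula} is the sum, over $M\mid M_I$, of the traces of Frobenius on $\mathcal F_M$ at $\bar x$.

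Let $b^\circ_{I,M}(f)$ and $b_{I,M}(f)$ be the sums of the traces on $\mathcal F_M$ over $Y_I^\circ(\FF_Q)$ and $Y_{I,M}(\FF_Q)$, respectively. By Grothendieck's trace formula, both have the form $\sum\pm\alpha^f$. With $u_{I,M}\coloneqq(Q-1)^{|I|}b^\circ_{I,M}$, we obtain the finite sum
\begin{equation}\label{e:J}
J(e,f)=\frac{Q^{-d}}{Q-1}\sum_M\ \sum_{I\subseteq\mathcal I_M\text{ vertical}}u_{I,M}(f)\,S_I(e,f).
\end{equation}
In particular, $J$ is regular.

Over $\overline\FF_q$, the sheaf $\mathcal F_M\otimes\overline\QQ_\ell$ is a sum of tame sheaves of rank one. Each has nontrivial monodromy around every component of $Y_I\setminus Y_{I,M}$, since $\varepsilon$ vanishes there to an order $A_i$ not divisible by $M$. So the cohomology of $\mathcal F_M$ on $Y_{I,M}$ equals its cohomology with compact support \cite[Sommes trig., 1.19]{De}. Poincar\'e duality now gives
\[
b_{I,M}(-f)=Q^{|I|-d-1}b_{I,M}(f).
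\]

Fix $M$. Apply Lemma~\ref{l:mobius} to the vertical subsets of $\mathcal I_M$, with $h=d+1$, and then Lemma~\ref{l:simplex}. This yields
\[
\sum_Iu_{I,M}(-f)S_I(-e,-f)=-Q^{-d-1}\sum_{I'}u_{I',M}(f)\sum_{I\subseteq I'\text{ vertical}}(-1)^{|I'\setminus I|}\,\overline S_I(e,f).
\]
If $I$ is not vertical, then no $k\in\NN_0^I$ satisfies $A\cdot k=ev_0$. So the inner sum is $S_{I'}(e,f)$, by inclusion--exclusion. Thus the change of signs multiplies the double sum in~\eqref{e:J} by $-Q^{-d-1}$. It multiplies $Q^{-d}/(Q-1)$ by $-Q^{2d+1}$, and the theorem follows.
\end{proof}

\section{Ideals over number rings}\label{s:ideals}

To prove Theorem~\ref{t:ideals} with an exceptional set independent of the number field, we separate the geometry of the Lie ring from the ramification. The latter is handled by the elementary Lemmas~\ref{l:F} and~\ref{l:G}. Throughout, $t=q^{-s}$, and $\len$ denotes length over $\oo$.

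\subsection{Submodules of finite modules}

For $\lambda\in\ZZ^l$, write $\bar\lambda=(\lambda_2,\dots,\lambda_l)$, and let $|\bar\lambda|$ be the sum of its entries. Define $F_\varnothing\coloneqq1$ and
\begin{equation}\label{e:F}
F_\lambda(q,t)\coloneqq\frac{F_{\bar\lambda}(q,qt)-t^{\lambda_1+1}q^{|\bar\lambda|}F_{\bar\lambda}(q,t/q)}{1-t}.
\end{equation}
Thus $F_\lambda$ is a sum of $2^l$ monomials in $q$ and $t$, with exponents affine in $\lambda$ and coefficients independent of $\lambda$. Each exponent of $t$ is a sum of some of the numbers $\lambda_j+1$.

Call $\lambda$ \emph{nearly decreasing} if all its entries are at least $-1$ and $\lambda_j\ge\lambda_k-1$ for all $j<k$. The recursions behind part (a) below are of a classical kind; see Stehling~\cite{St}. What matters here is that the formula stays valid slightly outside the cone of partitions.

\begin{lemma}\label{l:F}
\leavevmode
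\begin{enumerate}[label=(\alph*)]
\item Let $\lambda$ be nearly decreasing. If some entry is $-1$, then $F_\lambda=0$. Otherwise $F_\lambda(q,t)=\sum_{P'\le P}t^{\len(P/P')}$, where $P=\bigoplus_j\oo/\pi^{\lambda_j}$.
\item For any $\lambda\in\ZZ^l$, exchanging two adjacent entries that differ by $1$ does not change $F_\lambda$.
\item For any $\lambda\in\ZZ^l$, we have $F_{(-2-\lambda_j)_j}(q^{-1},t^{-1})=(-1)^lq^{\binom l2}t^lF_\lambda(q,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use induction on $l$. If $\bar\lambda$ has an entry $-1$, there is nothing to prove. If it does not and $\lambda_1=-1$, then $\bar\lambda=0$ and $F_{\bar\lambda}=1$, so $F_\lambda=0$.

In the remaining case put $a=\lambda_1+1$, so that $\pi^a$ annihilates $\bar P=\bigoplus_{j\ge2}\oo/\pi^{\lambda_j}$. Let $H_a$ be the generating function of the submodules of $\oo/\pi^a\oplus\bar P$. A submodule either lies in $\pi\oo/\pi^a\oplus\bar P$, or projects onto the first summand. In the second case it is given by a submodule $P'\le\bar P$ and an element of $\bar P/P'$. Hence
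\[
H_a=tH_{a-1}+F_{\bar\lambda}(q,qt).
\]
Likewise, a submodule either contains the socle of the first summand, or is the graph of one of the $|P'|$ homomorphisms from some $P'\le\bar P$ to $\oo/\pi^a$. Hence
\[
H_a=H_{a-1}+t^aq^{|\bar\lambda|}F_{\bar\lambda}(q,t/q).
\]
Subtracting shows that $H_{a-1}=F_\lambda$.

(b) By~\eqref{e:F}, it suffices to treat the first two entries. Write $\lambda=(\lambda_1,\lambda_2,\mu)$ and apply~\eqref{e:F} twice. The coefficients of $F_\mu(q,q^{\pm2}t)$ are symmetric in $\lambda_1$ and $\lambda_2$. The coefficient of $F_\mu(q,t)$ is $-q^{|\mu|}/(1-t)$ times
\[
\frac{(qt)^{\lambda_2+1}}{1-qt}+\frac{q^{\lambda_2+1}t^{\lambda_1+1}}{q-t}.
\]
For both $(\lambda_1,\lambda_2)=(k+1,k)$ and $(k,k+1)$, this equals $q(qt)^{k+1}(1-t^2)/((1-qt)(q-t))$.

(c) Denote the left side by $F^*_\lambda(q,t)$. Then
\[
(1-t^{-1})F^*_\lambda(q,t)=F^*_{\bar\lambda}(q,qt)-t^{\lambda_1+1}q^{|\bar\lambda|+2(l-1)}F^*_{\bar\lambda}(q,t/q).
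\]
By induction, the right side is $(-1)^{l-1}q^{\binom{l-1}2}(qt)^{l-1}(1-t)F_\lambda(q,t)$.
\end{proof}

\subsection{Generating submodules}

Let $R=\prod_{i=1}^g\OO_i$, where $\OO_i$ is a finite extension of $\oo$ with uniformizer $\Pi_i$, ramification index $e_i$ and residue degree $f_i$. Put $m=\sum_ie_if_i$, $Q_i=q^{f_i}$ and $T_i=t^{f_i}$. Fix $d,r\in\NN_0$, put $n=d+r$, and let $\mathcal P$ be the set of pairs $(i,a)$ with $1\le i\le g$ and $1\le a\le r$.

Let $\nu\in\ZZ^{\mathcal P}$. The \emph{block} of $(i,a)$ is the sequence of numbers $\lfloor(\nu_{ia}+j)/e_i\rfloor$ for $0\le j<e_i$, each repeated $f_i$ times. If $\nu_{ia}\ge0$, this is the type of $\OO_i/\Pi_i^{\nu_{ia}}$ as an $\oo$-module. For a total order $\prec$ on $\mathcal P$, let $\lambda_\prec(\nu)\in\ZZ^{rm}$ be the concatenation of the blocks in this order. Define
\[
G_\prec(\nu;q,t)\coloneqq\frac{\prod_{i}\prod_{a=1}^d(1-Q_i^{a-1}T_i)}{\prod_{j=0}^{dm-1}(1-q^jt)}\sum_{H\subseteq\mathcal P}\ \prod_{(i,a)\in H}\bigl(-Q_i^{d+a-1}T_i\bigr)\cdot F_{\lambda_\prec(\nu-1_H)}(q,q^{dm}t),
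\]
where $1_H$ is the indicator vector of $H$. This is a quasi-monomial function of $\nu$.

\begin{lemma}\label{l:G}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Suppose that $\nu_{i1}\ge\dots\ge\nu_{ir}\ge1-e_i$ for all $i$, and that $\lceil\nu_{ia}/e_i\rceil$ is weakly decreasing along $\prec$. If some $\nu_{ia}$ is negative, then $G_\prec(\nu;q,t)=0$. Otherwise
\[
G_\prec(\nu;q,t)=\sum_{\Lambda}t^{\len(P/\Lambda)},\qquad P=\bigoplus_i\Bigl(\OO_i^d\oplus\bigoplus_a\OO_i/\Pi_i^{\nu_{ia}}\Bigr),
\]
where $\Lambda$ runs over the $\oo$-submodules of finite index with $R\Lambda=P$.
\item For any $\nu\in\ZZ^{\mathcal P}$, put $\nu^*_{ia}\coloneqq1-2e_i-\nu_{ia}$. Then $G_\prec(\nu^*;q^{-1},t^{-1})=\chi\cdot G_\prec(\nu;q,t)$, where
\[
\chi\coloneqq(-1)^{mn}q^{\binom{mn}2}t^{mn}\prod_i\Bigl((-1)^nQ_i^{-\binom n2}T_i^{-n}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For every $H$, the entries in the block of $(i,a)$ for $\nu-1_H$ are $\lceil\nu_{ia}/e_i\rceil$ or $\lceil\nu_{ia}/e_i\rceil-1$. So every $\lambda_\prec(\nu-1_H)$ is nearly decreasing. By Lemma~\ref{l:F}(a), the term of $H$ vanishes if $\nu-1_H$ has a negative entry. This proves the first claim.

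Now let $\nu\ge0$. Use M\"obius inversion in the lattice of $R$-submodules of finite index in $P$. Only the submodules $P'$ containing $\bigoplus_i\Pi_iP_i$ contribute, where $P_i$ is the $i$-th component of $P$. If $P'$ has codimension $j_i$ in $P_i/\Pi_iP_i$, it contributes $\prod_i(-1)^{j_i}Q_i^{\binom{j_i}2}T_i^{j_i}$ times the generating function of all its $\oo$-submodules.

Fix $i$. List generators $x_1,x_2,\dots$ of the nonzero cyclic summands of $P_i$, with the free ones first and the others by decreasing order. In echelon form, $P'_i$ is generated by the elements $\Pi_ix_a$ for $a$ in a set $H_i$ of size $j_i$, together with elements
\[
x_a+\sum_{a'\in H_i,\ a'>a}c_{aa'}x_{a'}\qquad(a\notin H_i),
\]
where the $c_{aa'}$ are taken modulo $\Pi_i$. Sending $x_a$ to this element defines an automorphism of $P_i$. So $P'_i$ has the type of $P_i$ with the exponents in $H_i$ lowered by one; free summands stay free. There are $Q_i^{\sum_{a\in H_i}(a-1)-\binom{j_i}2}$ choices of the $c_{aa'}$. The total weight of $H_i$ is therefore $\prod_{a\in H_i}(-Q_i^{a-1}T_i)$.

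A submodule of $\oo^{dm}\oplus P''$, with $P''$ finite, is given by a sublattice of $\oo^{dm}$, a submodule of $P''$, and a homomorphism from the former to the quotient by the latter. So if $P''$ has generating function $F(t)$, then $\oo^{dm}\oplus P''$ has generating function $F(q^{dm}t)/\prod_{j<dm}(1-q^jt)$. Together with Lemma~\ref{l:F}(a), this gives the formula.

(b) We have $\nu^*-1_H=(-2e_i)_{i,a}-(\nu-1_{\mathcal P\setminus H})$, and for every integer $x$,
\[
\Bigl\lfloor\frac{-2e_i-x+j}{e_i}\Bigr\rfloor=-2-\Bigl\lfloor\frac{x+e_i-1-j}{e_i}\Bigr\rfloor .
\]
So $\lambda_\prec(\nu^*-1_H)$ arises from $\lambda_\prec(\nu-1_{\mathcal P\setminus H})$ by applying $x\mapsto-2-x$ and reversing each block. By Lemma~\ref{l:F}(b) the reversals have no effect. By Lemma~\ref{l:F}(c), the sum over $H$ is multiplied by
\[
(-1)^{rm}q^{\binom{rm}2}(q^{dm}t)^{rm}\prod_{(i,a)\in\mathcal P}\bigl(-Q_i^{d+a-1}T_i\bigr)^{-1}.
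\]
The fraction in front is multiplied by $(-1)^{dm}q^{\binom{dm}2}t^{dm}\prod_i\prod_{a=1}^d(-Q_i^{a-1}T_i)^{-1}$. The product of these two factors is $\chi$.
\end{proof}

\subsection{Proof of reciprocity at ramified primes}

\begin{proof}[Proof of Theorem~\ref{t:ideals}]
Choose $N$, depending only on $\cL$, such that three conditions hold for $p\nmid N$. First, $\cL\otimes\ZZ_p$ with the operators $B_k$ is a homogeneous system. Second, the $B_k$ and $\ad\cL$ generate the same $\ZZ_p$-algebra without unit. Third, $\cL/[\cL,\cL]$ has no $p$-torsion. In the notation of Subsection~\ref{ss:hom}, $r$ is the rank of $[\cL,\cL]$. Put $d=n-r$.

\smallskip\noindent\emph{The geometry of $\cL$.}
The functions $w^0$ and $\nu^0_a$ in~\eqref{e:refined} are integer combinations of valuations of tuples of polynomials over $\QQ$, since elementary divisors are determined by minors. By Hironaka's theorem there is a smooth projective variety $Y$, birational to $U$, on which these tuples generate invertible fractional ideals. We may assume that their divisors, and that of $(\det g)^{-n}dg$, are supported on a strict normal crossings divisor $\bigcup D_j$. Enlarge $N$ so that all this holds over $\ZZ[1/N]$. From now on, let $p\nmid N$.

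Put $Y_I=\bigcap_{j\in I}D_j$ and $Y_I^\circ=Y_I\setminus\bigcup_{j\notin I}D_j$, and let $u_I(Q)=(Q-1)^{|I|}|Y_I^\circ(\FF_Q)|$. We only consider sets $I$ with $Y_I\ne\varnothing$. As in~\cite{D87}, sort the points of $Y(\OO)$ by their reductions and by the vector $k$ of their orders of contact with the $D_j$. For every finite extension $\OO$ of $\ZZ_p$, however ramified, \eqref{e:refined} becomes
\begin{equation}\label{e:Denef}
\sum_M\Psi(w,\nu)=\frac{(Q-1)^2}{Q^{n^2}\Gamma_n(Q)}\sum_Iu_I(Q)\sum_{\substack{k\in\NN^I\\ \mu,b\ge0}}Q^{-\alpha(k)}\,\Psi\bigl(w^0(k)+\kappa\mu+nb,\ (\nu^0_a(k)+\mu)_a\bigr).
\end{equation}
Here $M$ runs over the $\OO$-ideals of finite index in $\cL\otimes\OO$, and $\alpha,w^0,\nu_a^0$ are now integral linear forms depending only on $\cL$.

An ideal $M$ of colength $w$ contains $\Pi^w(\cL\otimes\OO)$, where $\Pi$ is a uniformizer. So $\Pi^w$ annihilates the torsion of $M/[M,\cL\otimes\OO]$, that is, $\nu_1\le w$. Every $k\in\NN^I$ occurs over some $\OO$. Hence, for all real $k\ge0$ supported on $I$,
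\begin{equation}\label{e:ineq}
w^0(k)\ge\nu_1^0(k)\ge\dots\ge\nu^0_r(k)=0 .
\end{equation}
Moreover, if $0\ne k\in\NN_0^I$ and $w^0(k)=0$, then $\alpha(k)>0$, because there are only finitely many ideals of each index.

\smallskip\noindent\emph{A formula for the zeta function.}
Let $\oo$ be the unramified extension of $\ZZ_p$ of degree $f$, where $f$ is prime to $f_1\cdots f_g$, and let $q=p^f$. Then $R=\mathcal O_E\otimes\oo$ is a product of extensions $\OO_i$ of $\oo$ with invariants $(e_i,f_i)$. Put $L=\cL\otimes R$.

For an $\oo$-lattice $\Lambda\le L$ and $M=R\Lambda$, we have $[\Lambda,L]=[M,L]$. So the $\oo$-ideals of $L$ correspond to pairs consisting of an $R$-ideal $M=\prod_iM_i$ and an $\oo$-submodule that generates the $R$-module $M/[M,L]$. As $[M,L]=\sum_kB_kM$, this is the module $P$ of Lemma~\ref{l:G}(a), with $\nu_{ia}=\nu_a(M_i)$. Denote the generating function in that lemma by $G(\nu)$. Applying~\eqref{e:Denef} to each $\OO_i$ gives
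\begin{equation}\label{e:zeta}
\zeta^{(f)}(s)=\prod_i\frac{(Q_i-1)^2}{Q_i^{n^2}\Gamma_n(Q_i)(1-T_i^n)}\cdot\sum_{\bI=(I_1,\dots,I_g)}\Sigma_\bI(q,t)\prod_iu_{I_i}(Q_i),
\end{equation}
where
\[
\Sigma_\bI(q,t)\coloneqq\sum_{k_i\in\NN^{I_i},\ \mu_i\ge0}G(\nu)\prod_iQ_i^{-\alpha(k_i)}T_i^{w^0(k_i)+\kappa\mu_i},\qquad\nu_{ia}=\nu_a^0(k_i)+\mu_i .
\]
Let $\overline\Sigma_\bI$ be the same sum with $k_i\in\NN_0^{I_i}$. We claim that $\Sigma_\bI$ is a rational function, and that
\begin{equation}\label{e:claim}
\Sigma_\bI(q^{-1},t^{-1})=\chi\prod_i\Bigl((-1)^{|I_i|+1}T_i^{\kappa(2e_i-1)}\Bigr)\cdot\overline\Sigma_\bI(q,t).
\end{equation}

\smallskip\noindent\emph{Proof of the claim.}
Use the coordinates $z=(k_i,\ \mu_i+e_i-\frac12)_i$. They range over the set $\Xi=\prod_i\bigl(\ZZ^{I_i}\times(\ZZ+\frac12)\bigr)$, and $z\mapsto-z$ induces $\nu\mapsto\nu^*$. The functions
\[
y_{ia}(z)\coloneqq(\nu_{ia}+e_i-\tfrac12)/e_i
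\]
are linear in $z$. On $\Xi$ they stay at distance at least $1/(2e_i)$ from $\ZZ$, and $\lfloor y_{ia}\rfloor=\lceil\nu_{ia}/e_i\rceil$.

Triangulate the orthant $z\ge0$ into rational simplicial cones $C$, each carrying an order $\prec_C$ along which the $y_{ia}$ weakly decrease on $C$. Let $\psi_C(z;q,t)$ be the summand of $\Sigma_\bI$ with $G_{\prec_C}$ in place of $G$. It is quasi-monomial on all of $\Xi$. Its terms tend to zero along the edges of $C$, for the following reason. The exponents of $t$ in $G_{\prec_C}$ do not decrease along an edge. So the total exponent of $t$ increases, unless all $w^0(k_i)$ and $\mu_i$ are constant along the edge. In that case $\nu$ is constant by~\eqref{e:ineq}, and $\sum_if_i\alpha(k_i)$ increases.

Choose a generic, sufficiently small vector $z_0$ with positive entries. The cones $z_0+C$ partition the points of $\Xi$ with $k_i\in\NN^{I_i}$ and $\mu_i\ge1-e_i$. The cones $-z_0+C$ partition those with $k_i\in\NN_0^{I_i}$ and $\mu_i\ge1-e_i$. At a point of $\Xi\cap(\pm z_0+C)$, the $y_{ia}$ decrease along $\prec_C$ up to a small error, so their integer parts weakly decrease. By Lemma~\ref{l:G}(a), at such a point $G_{\prec_C}$ equals $G$ if all $\mu_i\ge0$, and vanishes otherwise. Therefore
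\[
\Sigma_\bI=\sum_C\ \sum_{z\in\Xi\cap(z_0+C)}\psi_C(z;q,t),\qquad\overline\Sigma_\bI=\sum_C\ \sum_{z\in\Xi\cap(-z_0+C)}\psi_C(z;q,t).
\]
By Lemma~\ref{l:G}(b), $\psi_C(-z;q^{-1},t^{-1})=\chi\prod_iT_i^{\kappa(2e_i-1)}\cdot\psi_C(z;q,t)$. Lemma~\ref{l:cone} now gives~\eqref{e:claim}.

\smallskip\noindent\emph{Conclusion.}
All denominators in~\eqref{e:zeta} are products of monomials and of factors $1-q^at^b$ with $(a,b)\ne(0,0)$. So for large $s$, \eqref{e:zeta} is a regular expression in $f$, valid for $f=1$ and for $f\equiv-1\pmod{f_1\cdots f_g}$. We change the sign of $f$.

The $Y_I$ are smooth and proper. By Poincar\'e duality and Lemma~\ref{l:mobius}, $u_I(Q_i)$ becomes $Q_i^{2-n^2}\sum_{I'\supseteq I}(-1)^{|I'|}u_{I'}(Q_i)$. By~\eqref{e:claim} and inclusion--exclusion, the sum over $\bI$ in~\eqref{e:zeta} is multiplied by
\[
\chi\prod_i\Bigl(-Q_i^{2-n^2}T_i^{\kappa(2e_i-1)}\Bigr).
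\]
By~\eqref{e:Gamma}, the product in front is multiplied by $\prod_i\bigl((-1)^{n+1}Q_i^{n^2-2+\binom n2}T_i^n\bigr)$. The total factor is
\[
(-1)^{mn}q^{\binom{mn}2}t^{mn}\prod_iT_i^{\kappa(2e_i-1)},
\]
and taking $f=1$ proves the theorem.
\end{proof}

\section{Further discussion}\label{s:further}

Formula~\eqref{e:zeta} contains more than the functional equation. The varieties $Y_I$ depend only on $\cL$, and the rational functions $\Sigma_\bI$ depend on $E$ only through the decomposition type of $p$. So neither base extension nor ramification brings any new variety into the ideal zeta function of a homogeneous Lie ring.

For $L=\cL\otimes\mathcal O_E\otimes\ZZ_p$ and $p$ large, Theorem~\ref{t:main}(b) also applies, and it has the symmetry factor of the unramified case. There is no conflict with Theorem~\ref{t:ideals}, since $Z_{L,B}$ depends on $e$ when $p$ ramifies. In this sense, the correction found by Schein and Voll measures the effect of changing the sign of $e$.

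We have not treated all primes. The bound $p_0(n)$ comes from spreading out Theorem~\ref{t:ADK}, and we give no estimate for it. In particular, Corollary~\ref{c:orders} does not cover wild ramification. Removing the bound appears to be hard. Indeed, $\oo_{e,f}/\Pi^e\cong\FF_Q[x]/(x^e)$, so for large $e$ the integrals $J(e,f)$ approximate integrals in characteristic $p$. For these, the usual proof of rationality requires resolution of singularities.

\begin{problem}
Decide whether Theorem~\ref{t:main} holds for every prime $p$, at least for ramification indices $e$ that are prime to $p$.
\end{problem}

\end{document}
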